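\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\Im}{\operatorname{Im}}
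\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}

\title[Cutoff for Exclusion Processes out of Equilibrium]
{Stable Symbols and Cutoff for Exclusion Processes out of Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An exclusion process is {\em out of equilibrium} if it exchanges particles
with reservoirs of unequal densities. It is then irreversible, and in general
no formula for its stationary law is known. For the symmetric exclusion
process on an arbitrary finite network, with arbitrary reservoir densities
bounded away from $0$ and $1$, we determine the mixing time up to a bounded
number of relaxation times. In particular, cutoff occurs if and only if the
product condition holds. This criterion was known for equal densities, and
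cutoff with unequal densities was known on the segment. We obtain matching
results for relative entropy, the $L^2$ and $L^\infty$ distances and
separation, and a Gaussian cutoff profile on diffusive networks. The proofs
rest on the Borcea--Br\"and\'en principle that the symbol of a stability
preserver is stable in twice as many variables. From it we derive a
dimension-free converse to the Cram\'er--Rao inequality.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}\label{s-intro}

In 1983 Spohn \cite{Sp} showed that a lattice gas placed between two
reservoirs of different densities develops correlations across the whole
sample. The symmetric exclusion process with reservoirs has since served as
the basic model of a nonequilibrium steady state, see \cite{De}. A natural
question is how long it takes to reach this state, and whether it does so
abruptly.

When all reservoirs have the same density, the process is reversible with
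respect to a product measure, and Salez \cite{Sa} answered the question on
every network. Both properties are lost when the densities differ. On the
segment, cutoff was then conjectured by Gantert, Nestoridi and Schmid
\cite{GNS} and proved by Tran \cite{Tr}. To our knowledge the problem for
general networks has remained open. In this paper we
\begin{itemize}
\item[(1)] locate the mixing time and characterize cutoff on every network,
for arbitrary reservoir densities bounded away from $0$ and $1$;
\item[(2)] show that mixing in separation and in $L^\infty$ takes twice as
long;
\item[(3)] prove that the cutoff profile is Gaussian under two conditions on a
single random walk;
\item[(4)] prove an inequality for stable polynomials in proper position, from
which the upper bounds in (1) and the profile in (3) are deduced.
\end{itemize}

A {\em network} consists of a finite set $V$ with $n$ elements, conductances
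$c_{xy}=c_{yx}\ge0$ whose support connects $V$, and reservoir rates
$\kappa_x\ge0$ that are not all zero. Fix $\delta\in(0,1/4]$ and reservoir
densities $\rho_x\in[\delta,1-\delta]$, $x\in V$.

\begin{definition}
The {\em exclusion process with reservoirs} is the Markov chain on $\{0,1\}^V$
with generator
\begin{align*}
\cL f(\eta)={}&\sum_{\{x,y\}}c_{xy}\bigl[f(\eta^{xy})-f(\eta)\bigr]\\
&+\sum_x\kappa_x\bigl[\rho_xf(\eta^{x,1})+(1-\rho_x)f(\eta^{x,0})-f(\eta)\bigr].
\end{align*}
Here $\eta^{xy}$ is $\eta$ with the coordinates $x,y$ exchanged, and
$\eta^{x,i}$ is $\eta$ with the coordinate $x$ set to $i$.
\end{definition}

Let $\cP_t=e^{t\cL}$, let $\pi$ be the stationary law and let
$\bar\rho\in\RR^V$ be its mean. Put
\begin{align*}
d(t)&=\max_\eta\|\cP_t(\eta,\cdot)-\pi\|_{\TV},&
\chi^2(t)&=\max_\eta\sum_\xi\frac{\cP_t(\eta,\xi)^2}{\pi(\xi)}-1,\\
d_{\mathrm{sep}}(t)&=\max_{\eta,\xi}\Bigl(1-\frac{\cP_t(\eta,\xi)}{\pi(\xi)}\Bigr),&
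d_\infty(t)&=\max_{\eta,\xi}\Bigl|\frac{\cP_t(\eta,\xi)}{\pi(\xi)}-1\Bigr|,
\end{align*}
and $\tmix(\alpha)=\min\{t\ge0:d(t)\le\alpha\}$. A sequence of chains has
{\em cutoff} if $\tmix(\alpha)/\tmix(1/4)\to1$ for every $\alpha\in(0,1)$.

A single walk that is killed at the reservoirs has the generator
$$
\Delta f(x)=\sum_yc_{xy}[f(y)-f(x)]-\kappa_xf(x)
$$
and the semigroup $P_t=e^{t\Delta}$. Denote the eigenvalues of $-\Delta$ by
$0<\la<\la_2\le\cdots$, and let $\psi$ be the positive unit eigenvector for
$\la$. All $\ell^p$ norms refer to counting measure. Define
$$
Z(t)=\|P_t\one\|_2^2=\|P_{2t}\one\|_1,
$$
and let $t_*$ be the solution of $Z(t_*)=1$. These objects do not depend on
the densities. The equilibrium theorem reads as follows.

\begin{theorem}[Salez \cite{Sa}]\label{t-salez}
If $\rho_x=\rho$ for all $x$, and $\rho_*=\min(\rho,1-\rho)$, then
$d(t)\ge Z(t)/(4+Z(t))$ and $\chi^2(t)\le\exp(Z(t)/\rho_*)-1$.
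\end{theorem}

Our main result removes the assumption of equal densities. Throughout, $A$
denotes an absolute constant whose value may change from one statement to the
next.

\begin{theorem}\label{t-main}
For every network, all densities $\rho_x\in[\delta,1-\delta]$ and all $t\ge0$,
$$
d(t)\ge\frac{Z(t)}{4+Z(t)}\qquad\text{and}\qquad
\chi^2(t)\le\exp\bigl(\delta^{-A}Z(t)\bigr)-1.
$$
\end{theorem}

\begin{corollary}[Cutoff criterion]\label{c-cutoff}
For all $\alpha\in(0,1)$,
$$
|\tmix(\alpha)-t_*|\le\frac A\la\log\frac1{\delta\alpha(1-\alpha)}.
$$
For fixed $\delta$, a sequence of exclusion processes with reservoirs has
cutoff if and only if it satisfies the product condition
$\la\,\tmix(1/4)\to\infty$, or equivalently $\la t_*\to\infty$.
\end{corollary}

Thus driving a current through a network changes the mixing time by at most a
bounded multiple of $1/\la$. Relative entropy is at most $\log(1+\chi^2)$, and
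it is large whenever the total variation distance is close to $1$. Hence the
mixing times in relative entropy and in $L^2$ are also $t_*+O(1/\la)$. By the
next theorem, those in separation and in $L^\infty$ are $2t_*+O(1/\la)$ at
every precision in $(0,1)$.

\begin{theorem}\label{t-sup}
Under the assumptions of Theorem \ref{t-main},
$$
1-\exp\bigl(-\delta Z(t/2)\bigr)\le d_{\mathrm{sep}}(t)\le d_\infty(t)
\le\exp\bigl(\delta^{-A}Z(t/2)\bigr)-1.
$$
\end{theorem}

We can also describe the distance inside the cutoff window.

\begin{theorem}[Gaussian profile]\label{t-profile}
Fix $\delta$ and consider a sequence of networks with $n\to\infty$ such that
\begin{equation}\label{e-hyp}
\max_xP_{1/\la}(x,x)=O(1/n)\qquad\text{and}\qquad
(\la_2/\la-1)\log n\to\infty.
\end{equation}
There are numbers $\sigma_n\in[2,\delta^{-A}]$ such that, at time
$t=(\frac12\log n+s)/\la$,
$$
\|\cP_t(\eta,\cdot)-\pi\|_{\TV}
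=\erf\left(\frac{\sigma_n\,|\langle\eta-\bar\rho,\psi\rangle|}{\sqrt{8n}}\,
e^{-s}\right)+o(1),
$$
uniformly in $\eta$ and in bounded $s$. In particular, there are times
$t_n=(\frac12\log n+O(1))/\la$ such that
$d(t_n+s/\la)\to\erf(e^{-s}/\sqrt8)$ for all $s\in\RR$.
\end{theorem}

The proofs use no formula for $\pi$. They are based on the geometry of zeros.
Let $\HH$ be the open upper half-plane. A polynomial is {\em stable} if it has
no zero with all variables in $\HH$, and {\em real stable} if it is also real.
A real measure $\nu$ on $\{0,1\}^V$ has the generating polynomial
$g_\nu(z)=\sum_\zeta\nu(\zeta)z^\zeta$. A probability measure is
{\em strongly Rayleigh} if this polynomial is stable \cite{BBL}.

Borcea and Br\"and\'en \cite[Theorem 1.2]{BB} proved that an operator $T$ in
the Weyl algebra preserves stability exactly when its symbol $F_T(z,-w)$ is
stable in $z$ and $w$ together. The exclusion semigroup is known to preserve
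stability, and in the study of mixing this has been used to obtain negative
dependence at a fixed time \cite{Sa,Tr}. We use the second set of variables of
its symbol, which record the initial density profile. Joint stability shows
that the law at time $t$ and its derivative with respect to this profile are in
proper position in the sense of \cite[Lemma 2.2]{BB}. This leads to the
following notion.

\begin{definition}\label{d-proper}
Let $\mu$ be a strongly Rayleigh measure with full support on $\{0,1\}^V$, and
let $\phi$ be a real function with $\mu$-mean zero. We call $(\mu,\phi)$ a
{\em proper pair} if $\cR=g_{\phi\mu}/g_\mu$ satisfies $\Im\cR\ge0$ on $\HH^V$.
\end{definition}

\begin{theorem}[Reverse Cram\'er--Rao inequality]\label{t-CR}
Let $(\mu,\phi)$ be a proper pair and let $0<\eps\le1/4$. Let $\zeta$ have law
$\mu$, and obtain $\eta$ by flipping each coordinate of $\zeta$ independently
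with probability $\eps$. Put
$$
\hat\phi(\eta)=\EE[\phi(\zeta)\mid\eta],\qquad q_x=\EE[\phi(\zeta)\zeta_x].
$$
Then $\EE e^{\theta\hat\phi(\eta)}\le\exp(\eps^{-A}\theta^2\|q\|_2^2)$ for all
$\theta\in\RR$.
\end{theorem}

If $\phi$ is the logarithmic derivative of a family of measures, then $q$ is
the velocity of the mean, and $\EE\hat\phi^2$ is the Fisher information
contained in $\eta$. Since the coordinates are negatively correlated, the
Cram\'er--Rao inequality gives $\EE\hat\phi^2\ge\|q\|_2^2$. Theorem \ref{t-CR}
shows that no statistic beats a linear one by more than a constant factor,
whatever the dimension.

\begin{remark}
Our results do not cover reservoirs of density exactly $0$ or $1$, and for
equal densities the constant in Theorem \ref{t-salez} is better than ours. The
number $\sigma_n^2$ is a Fisher information, defined in \eqref{e-sigma}. We do
not evaluate it in closed form.
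\end{remark}

\subsubsection*{A short guide to earlier work.}
Besides \cite{GNS,Sa,Tr}, the closest results are the following. Gon\c calves,
Jara, Marinho and Menezes \cite{GJMM} found the profile on the segment for
equal densities and smooth initial data. Schulman and Sinclair \cite{SS} study
mixing times and spectra out of equilibrium on general graphs. The preprint
\cite{Ch1} states cutoff profiles, with or without reservoirs, for lattices and
other graph sequences that satisfy geometric and spectral convergence
assumptions and a local averaging lemma. Theorems \ref{t-main} and \ref{t-sup}
make no assumption on the network. Cutoff for the process without reservoirs,
which is reversible, is treated in \cite{Ch2,HKS}. None of these papers is used
in our proofs, except that the lower bound on $d(t)$ is obtained as in
\cite{Sa}.

Several of our tools are borrowed. That exclusion dynamics preserves stability
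is due to Borcea, Br\"and\'en and Liggett \cite{BBL}; for reservoirs see
\cite{Wa}. Lemma \ref{l-three}(a) is well known \cite{BBL,PP}. Lemma
\ref{l-three}(b) is a discriminant form of Br\"and\'en's Rayleigh inequalities
\cite{Br}, compare \cite{WW}. The observation process in Section \ref{s-noise}
is Eldan's stochastic localization \cite{El} in the form given in \cite{EM},
and its use as a Lipschitz transport of Gaussian measure appears in \cite{MS}.
Lemma \ref{l-szasz} is Knese's version \cite{Kn} of an inequality of Sz\'asz.
The last step of Section \ref{s-profile} follows Le Cam's method of local
asymptotic normality.

\section{Basic properties of proper pairs and the symbol of the
semigroup}\label{s-basic}

We often use Hurwitz' theorem: on a connected open set, a locally uniform limit
of zero-free holomorphic functions is zero-free or identically zero.

\subsection{Pick functions and a three-point inequality}

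By a {\em Pick function} we mean a real rational function $f$ with $\Im f\ge0$
on $\HH$. It has the form $f(r)=a+a_0r+\sum_{j\ge1}a_j/(r_j-r)$ with $a,r_j$
real and all $a_j\ge0$. Termwise differentiation gives the next lemma.

\begin{lemma}\label{l-pick}
Let $f$ be a Pick function. If $f$ has no pole in $[0,\infty)$, then it is
concave there. If $f$ has no pole in $(-R,R)$, then $|f''(0)|\le2f'(0)/R$.
\end{lemma}

Let $(\mu,\phi)$ be a proper pair. For $b\in\RR^V$ let $\mu^b$ be the
probability measure proportional to $e^{\langle b,\zeta\rangle}\mu(\zeta)$,
with expectation $\EE^b$. Write $m(b)$ and $C(b)$ for its mean and covariance
matrix, so that $C=\nabla m$. Put
\begin{gather*}
\Theta(b)=\EE^b\phi=\cR(e^b),\qquad
q(b)=\nabla\Theta(b)=\EE^b[(\phi-\Theta)(\zeta-m)],\\
J_{xy}(b)=\partial_x\partial_y\Theta(b)
=\EE^b[(\phi-\Theta)(\zeta_x-m_x)(\zeta_y-m_y)].
\end{gather*}
The vector $q$ of Theorem \ref{t-CR} is $q(0)$. Positive dilations preserve
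$\HH$, so $(\mu^b,\phi-\Theta(b))$ is again a proper pair. Also $(\mu,0)$ is
proper for every strongly Rayleigh $\mu$ with full support.

\begin{lemma}\label{l-three}
At every $b\in\RR^V$ the following hold.
\begin{itemize}
\item[(a)] $C_{xy}\le0$ for $x\ne y$, and $\sum_y|C_{xy}|\le2C_{xx}$. In
particular, $C$ has operator norm at most $1/2$.
\item[(b)] $q_x\ge0$, and $J_{xy}^2\le-4C_{xy}q_xq_y$ for $x\ne y$.
\item[(c)] $\sum_{x,y}J_{xy}^2\le\|q\|_2^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $b=0$. For $x\ne y$ substitute
$$
z_x=\frac{1+(1-m_x)u}{1-m_xu},\qquad z_y=\frac{1+(1-m_y)v}{1-m_yv},
$$
and set the other variables equal to $1$. Both M\"obius maps preserve $\HH$.
Since $(1-m_xu)z_x^{\zeta_x}=1+u(\zeta_x-m_x)$, we get
$$
(1-m_xu)(1-m_yv)\,g_\mu=1+C_{xy}uv,\qquad
\cR=\frac{q_xu+q_yv+J_{xy}uv}{1+C_{xy}uv}.
$$
The polynomial $1+C_{xy}uv$ is stable by Hurwitz' theorem, so $C_{xy}\le0$.

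Next, set all variables of $g_\mu$ except $z_x$ equal to $r$, and write the
result as $p_0(r)+z_xp_1(r)$. By stability $f=p_0/p_1$ is a Pick function. It
is finite and positive on $[0,\infty)$, so concavity gives $f'(1)\le f(1)$.
Now $f'(1)/f(1)$ is the mean of $\sum_{y\ne x}\zeta_y$ given $\zeta_x=0$, minus
its mean given $\zeta_x=1$. This equals $-\sum_{y\ne x}C_{xy}/C_{xx}$. As
$C_{xx}\le1/4$, part (a) follows.

By continuity $\Im\cR\ge0$ at all points of $\overline\HH{}^V$ where
$g_\mu\ne0$. Hence the partial derivatives of $\cR$ are nonnegative at the real
points where $g_\mu\neq0$. In particular $q_x\ge0$. Differentiating in $u$ at
$u=0$ gives
$$
q_x+J_{xy}v-C_{xy}q_yv^2\ge0
$$
for all real $v\ne1/m_y$, and thus for all real $v$. The discriminant of this
polynomial is therefore nonpositive, which proves (b).

Finally, $\zeta_x^2=\zeta_x$ implies $J_{xx}=(1-2m_x)q_x$, that is,
$J_{xx}^2=(1-4C_{xx})q_x^2$. Together with (b) this yields
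$\sum_{x,y}J_{xy}^2\le\|q\|_2^2-4\langle q,Cq\rangle$. Since $C$ is positive
semidefinite, (c) follows.
\end{proof}

The increments of $\Theta$ are controlled by its gradient at one endpoint.

\begin{lemma}\label{l-harnack}
For all $b,k\in\RR^V$,
$$
|\Theta(b+k)-\Theta(b)|\le\sum_xq_x(b)\bigl(e^{|k_x|}-1\bigr).
$$
Moreover, $\phi(\zero)\le-\|q(0)\|_1$.
\end{lemma}

\begin{proof}
Assume that $b=0$ and put $v_x=e^{|k_x|}-1$. The Pick function
$f(r)=\cR(\one+rv)$ has no pole in $[0,\infty)$ and vanishes at $0$. Since
$\Theta$ is nondecreasing in each variable and $f$ is concave,
$$
\Theta(k)\le\Theta(|k|)=f(1)\le f'(0)=\langle q(0),v\rangle.
$$
The change $\zeta\mapsto\one-\zeta$, $\phi\mapsto-\phi$ replaces $\cR(z)$ by
$-\cR(1/z)$. It therefore gives a proper pair with the same vector $q(0)$, and
this yields the lower bound on $\Theta(k)$.

For the last claim take $f(r)=\cR(r\one)$. By concavity
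$\phi(\zero)=f(0)\le f(1)-f'(1)=-\|q(0)\|_1$.
\end{proof}

\subsection{The symbol}

In this subsection the densities may be any numbers in $[0,1]$. For
$w\in\CC^V$ define
$$
\Phi_t(w,\xi)=\sum_\eta\cP_t(\eta,\xi)\prod_xw_x^{\eta_x}(1-w_x)^{1-\eta_x},
$$
and abbreviate $\Phi_t(w,\cdot)$ to $\Phi_t(w)$. Its total mass is $1$. For
$w\in[0,1]^V$ it is the law at time $t$ of the process started from the product
measure with mean $w$. For $w\in(0,1)^V$ it has full support, and we define the
{\em score} in the direction $h\in\RR^V$ by
$$
\phi_{w,h}(\xi)=\frac d{dr}\Big|_{r=0}\log\Phi_t(w+rh,\xi).
$$
The mean $u$ of $\Phi_t(w)$ solves $\dot u_x=(\Delta u)_x+\kappa_x\rho_x$, so
\begin{equation}\label{e-mean}
\sum_\xi\Phi_t(w,\xi)\,\xi=\bar\rho+P_t(w-\bar\rho).
\end{equation}

Let $\cT_t$ be the operator $g_\nu\mapsto g_{\nu\cP_t}$, extended linearly to
complex multi-affine polynomials. We define its {\em symbol} by
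$$
G_t(z,w)=\cT_t\Bigl[\prod_x(1-w_x+w_xz_x)\Bigr]=\sum_\xi\Phi_t(w,\xi)z^\xi.
$$

\begin{proposition}\label{p-symbol}
One has $G_t(z,w)\ne0$ whenever $\Im z_x>0$ and $\Im w_x\le0$ for all $x$. In
particular, $G_t(z,-w)$ is stable in all $2n$ variables.
\end{proposition}

\begin{proof}
For such $w$ the product $\prod_x(1-w_x+w_xz_x)$ is stable in $z$, and
$G_t(\one,w)=1$. By the Lie--Trotter formula and Hurwitz' theorem it suffices
to check that two elementary steps preserve the stability of a multi-affine
polynomial $f$. This is known \cite{BBL,Wa}, but we include the argument since
we need complex coefficients.

Resampling the site $x$ with probability $\theta<1$ maps $f$, as a function of
$z_x$, to
$$
(1-a+az_x)\,f\Bigl(\frac{1-a'+a'z_x}{1-a+az_x}\Bigr),\qquad
a=\theta\rho_x,\quad a'=a+1-\theta.
$$
The M\"obius map is real with determinant $1-\theta>0$, so stability is
preserved.

A random exchange of $x$ and $y$ maps $f$ to a convex combination of $f(z)$ and
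$f(z^{xy})$. Fix $z\in\HH^V$. Choose a M\"obius map
$\omega(u)=(a_1u+a_2)/(a_3u+a_4)$ of the unit disk onto $\HH$ and $r\in[0,1)$
with $\omega(r)=z_x$ and $\omega(-r)=z_y$. Keeping the other variables fixed,
put $p(u)=(a_4^2-a_3^2u^2)f(\omega(u),\omega(-u))$. This is a polynomial of
degree at most two with no zero in the open disk. Therefore
$f(z)/f(z^{xy})=p(r)/p(-r)$ is a product of two numbers of the form
$(1-\beta r)/(1+\beta r)$ with $|\beta|\le1$. Each has positive real part, so
the product does not lie in $(-\infty,0]$. Hence no convex combination of
$f(z)$ and $f(z^{xy})$ vanishes.
\end{proof}

\begin{corollary}\label{c-symbol}
Let $t\ge0$.
\begin{itemize}
\item[(a)] If $w\in(0,1)^V$ and $h\in[0,\infty)^V$, then
$(\Phi_t(w),\phi_{w,h})$ is a proper pair with $q(0)=P_th$.
\item[(b)] For each $\xi$ the polynomial $w\mapsto\Phi_t(w,\xi)$ is real stable.
For each $x$ so is $(w,z)\mapsto\Phi_t(-w,\xi^{x,0})+z\Phi_t(-w,\xi^{x,1})$.
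\end{itemize}
\end{corollary}

\begin{proof}
For $z\in\HH^V$, all zeros $r_j$ of $r\mapsto G_t(z,w+rh)$ lie in $\HH$. Its
logarithmic derivative at $0$ is $\cR(z)=-\sum_j1/r_j$, which has nonnegative
imaginary part. The value of $q(0)$ comes from differentiating \eqref{e-mean}.
This proves (a).

For (b), divide $G_t(z,-w)$ by those $z_y$ for which $\xi_y=1$. Let these
variables tend to $\infty$ and the others to $0$ along the positive imaginary
axis. Do this either for all $y$ or for all $y\ne x$. The limits are not
identically zero, so they are stable. Finally, a real polynomial is stable if
and only if it is stable after all its variables change sign.
\end{proof}

\section{Noisy observations and the reverse Cram\'er--Rao
inequality}\label{s-noise}

In this section $(\mu,\phi)$ is a proper pair, $\zeta$ has law $\mu$, and
$q=q(0)$. The letter $K$ stands for positive quantities that depend only on
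$\eps$ and are at most $\eps^{-A}$.

\subsection{Gaussian observations}

Let $B$ be a standard Brownian motion in $\RR^V$, independent of $\zeta$, and
put
$$
Y_s=s(\zeta-\tfrac12\one)+B_s.
$$
By Bayes' formula, the law of $\zeta$ given $(Y_u)_{u\le s}$ is $\mu^{Y_s}$. The
innovation theorem \cite[Chapter 7]{LS} states that
\begin{equation}\label{e-sde}
dY_s=\bigl(m(Y_s)-\tfrac12\one\bigr)\,ds+dW_s,
\end{equation}
where $W$ is a standard Brownian motion for the filtration of $Y$.

\begin{proposition}\label{p-gauss}
For all $s\ge0$ one has $\EE\,\Theta(Y_s)^2\le(e^s-1)\|q\|_2^2$.
\end{proposition}

\begin{proof}
For every function $f$ the process $\EE^{Y_s}f$ is a bounded martingale. By
It\^o's formula its differential is $\langle\nabla_b\EE^bf,dW_s\rangle$,
evaluated at $b=Y_s$. In particular,
$$
d\Theta(Y_s)=\langle q(Y_s),dW_s\rangle,\qquad dm(Y_s)=C(Y_s)\,dW_s.
$$
Since $q(b)=\EE^b[\phi\zeta]-\Theta(b)m(b)$, the only drift in $q(Y_s)$ comes
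from the covariation of $\Theta$ and $m$. Thus
$$
dq(Y_s)=J(Y_s)\,dW_s-C(Y_s)q(Y_s)\,ds.
$$
All coefficients are bounded, so Lemma \ref{l-three}(c) gives
$$
\frac d{ds}\EE\|q(Y_s)\|_2^2
=\EE\Bigl[\sum_{x,y}J_{xy}(Y_s)^2-2\langle q(Y_s),C(Y_s)q(Y_s)\rangle\Bigr]
\le\EE\|q(Y_s)\|_2^2.
$$
Hence $\EE\|q(Y_s)\|_2^2\le e^s\|q\|_2^2$. As $\Theta(0)=0$, the claim follows
from It\^o's isometry.
\end{proof}

\begin{lemma}\label{l-degrade}
Let $X$ be a function of $Y_s$ and of auxiliary randomness independent of
$(\zeta,B)$. Suppose that the law of $\zeta$ given $X$ is $\mu^H$ for some
$H=H(X)\in\RR^V$. Then
$$
\EE\bigl[\Theta(H)^2+\|q(H)\|_2^2\bigr]\le5e^s\|q\|_2^2.
$$
\end{lemma}

\begin{proof}
Put $U=Y_{s+1}-Y_s$ and $M=\Theta(Y_{s+1})$. Then $U$ is the sum of
$\zeta-\frac12\one$ and a standard Gaussian vector independent of $(\zeta,X)$.
So $\Cov(U\mid X)=I+C(H)$, which has norm at most $3/2$.

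The variable $M$ is the conditional mean of $\phi(\zeta)$ given
$(Y_u)_{u\le s+1}$ and the auxiliary randomness, and these data determine $X$
and $U$. Therefore
$$
\Theta(H)=\EE[M\mid X],\qquad q(H)=\Cov(\phi(\zeta),U\mid X)=\Cov(M,U\mid X).
$$
By Cauchy--Schwarz, $\|q(H)\|_2^2\le\frac32\Var(M\mid X)$. The expectation in
the lemma is thus at most $\frac32\EE M^2\le\frac32e^{s+1}\|q\|_2^2$.
\end{proof}

\begin{lemma}\label{l-conc}
Let $s\ge1$ and let $\Gamma$ be a standard Gaussian vector in $\RR^V$,
independent of $(\zeta,B)$. If $F$ is a Lipschitz function of $(Y_s,\Gamma)$ for
the Euclidean norm, then
$$
\Var F\le se^s\,\EE\|\nabla F\|_2^2,\qquad
\EE e^{F-\EE F}\le\exp\bigl(\tfrac12se^s\operatorname{Lip}(F)^2\bigr).
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l-three}(a) the drift in \eqref{e-sde} is $\frac12$-Lipschitz.
Hence $Y_s$ is the limit in law of $y_N$, where $y_0=0$,
$$
y_j=y_{j-1}+\frac sN\bigl(m(y_{j-1})-\tfrac12\one\bigr)+\sqrt{s/N}\,\Gamma_j,
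\qquad1\le j\le N,
$$
and the $\Gamma_j$ are independent standard Gaussian vectors. Changing each
$\Gamma_j$ by $v_j$ changes $y_N$ by at most
$$
e^{s/2}\sqrt{s/N}\sum_j\|v_j\|_2\le\Bigl(se^s\sum_j\|v_j\|_2^2\Bigr)^{1/2}.
$$
So $(y_N,\Gamma)$ is a $\sqrt{se^s}$-Lipschitz image of a standard Gaussian
vector, and it satisfies both bounds by the Gaussian Poincar\'e and
concentration inequalities \cite{Le}. The bounds pass to the limit when $F$ is
smooth and bounded with bounded gradient. They extend to Lipschitz $F$ by
truncation and mollification, because $(Y_s,\Gamma)$ has a density.
\end{proof}

\subsection{Proof of Theorem \ref{t-CR}}

Lemma \ref{l-harnack} is useful only for bounded fields. We therefore insert,
between $Y_s$ and $\eta$, an observation with a bounded likelihood ratio at
each site.

\begin{proof}[Proof of Theorem \ref{t-CR}]
If $q=0$, then $\Theta\equiv0$ by Lemma \ref{l-harnack}, so $\phi=0$. Assume
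that $q\ne0$. Let $s=32\log(1/\eps)>16$, let $f$ be the nearest point map from
$\RR$ onto $[-s/4,s/4]$, and put
$$
X_x=f(Y_{s,x})+\Gamma_x,\qquad x\in V.
$$
Given $\zeta$, the $X_x$ are independent, and $Y_{s,x}$ is normal with mean
$\pm s/2$ and variance $s$. The indicator of $X_x>0$ differs from $\zeta_x$ with
a probability that does not depend on $\zeta_x$ and is at most
$\frac12e^{-s/32}+\frac12e^{-s^2/32}\le\eps$. We may therefore construct $\eta$
from these indicators by further independent flips.

Let $\ell$ be the logarithm of the ratio of the densities of $X_x$ given
$\zeta_x=1$ and given $\zeta_x=0$. We claim that
\begin{equation}\label{e-ell}
|\ell|\le s,\qquad|\ell'|\le s/2.
\end{equation}
Indeed, the two conditional laws of $f(Y_{s,x})$ have density ratio $e^y$ at
each point $y\in(-s/4,s/4)$. Each of their atoms has mass at least
$\PP(\Gamma_x>\frac34\sqrt s)\ge e^{-s}$. So their ratio lies in
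$[e^{-s},e^s]$, and this persists after convolution. Moreover, $\ell'$ is the
difference of two conditional means of $f(Y_{s,x})$. This proves \eqref{e-ell}.

The law of $\zeta$ given $X$ is $\mu^H$ with $H_x=\ell(X_x)$. By \eqref{e-ell},
$H$ takes values in $[-s,s]^V$ and is an $s$-Lipschitz function of
$(Y_s,\Gamma)$. Consider the set
$$
S=\bigl\{b\in[-s,s]^V:\Theta(b)^2+\|q(b)\|_2^2\le10e^s\|q\|_2^2\bigr\},
$$
and let $D$ be the Euclidean distance from $H$ to $S$. By Lemma
\ref{l-degrade} and Markov's inequality, $\PP(D=0)\ge1/2$. By Lemma
\ref{l-conc}, both tails of $D-\EE D$ at level $u$ are at most
$\exp(-u^2/(2s^3e^s))$. It follows that
$$
\PP(D>u)\le2\exp\bigl(-u^2/(8s^3e^s)\bigr),\qquad u\ge0.
$$

Now apply Lemma \ref{l-harnack} at a point $b\in S$ nearest to $H$. Since
$e^{|k|}-1\le e^{2s}|k|$ for $|k|\le2s$, we obtain
$$
|\Theta(H)|\le|\Theta(b)|+e^{2s}\|q(b)\|_2D\le K\|q\|_2(1+D).
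$$
Thus $\PP(|\Theta(H)|>u\|q\|_2)\le2e^{-u^2/K}$. As $\Theta(H)$ has mean zero,
this implies $\EE e^{\theta\Theta(H)}\le\exp(K\theta^2\|q\|_2^2)$. Finally,
$\hat\phi(\eta)=\EE[\Theta(H)\mid\eta]$, and Jensen's inequality completes the
proof.
\end{proof}

We record three related bounds. Write $D_xF(\eta)=F(\eta^{x,1})-F(\eta^{x,0})$.

\begin{lemma}\label{l-extra}
In the setting of Theorem \ref{t-CR},
$$
|\hat\phi|\le K\|q\|_1,\qquad\sum_x\EE(D_x\hat\phi(\eta))^2\le K\|q\|_2^2,
$$
and $\Var F(\eta)\le K\sum_x\EE(D_xF(\eta))^2$ for every $F:\{0,1\}^V\to\RR$.
\end{lemma}

\begin{proof}
The law of $\zeta$ given $\eta$ is $\mu^{b(\eta)}$, where
$b_x(\eta)=(2\eta_x-1)\log\frac{1-\eps}\eps$. So $\hat\phi(\eta)=\Theta(b(\eta))$,
and Lemma \ref{l-harnack} gives $|\hat\phi|\le\|q\|_1/\eps$ and
$|D_x\hat\phi(\eta)|\le\eps^{-2}q_x(b(\eta))$. The second bound now follows from
Lemma \ref{l-degrade}, with $\eta$ in the role of $X$.

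In the construction above, the $\eta_x$ are independent given $Y_s$, and
$\PP(\eta_x=1\mid Y_s)$ is a $1$-Lipschitz function of $Y_{s,x}$. The
Efron--Stein inequality gives
$\EE\Var(F\mid Y_s)\le\frac14\sum_x\EE(D_xF)^2$. The function
$\bar F(Y_s)=\EE[F\mid Y_s]$ satisfies
$|\partial_x\bar F|\le\EE[|D_xF|\mid Y_s]$ almost everywhere. Hence
$\Var\bar F\le se^s\sum_x\EE(D_xF)^2$ by Lemma \ref{l-conc}. Adding the two
estimates proves the last claim.
\end{proof}

\section{Two-sided estimates and the cutoff criterion}\label{s-main}

From now on $K$ stands for positive quantities that depend only on $\delta$ and
are at most $\delta^{-A}$. We write $\EE_w$ for expectation under $\Phi_t(w)$,
and $|h|$ for the vector with entries $|h_x|$. Put
$$
Q=[\delta,1-\delta]^V,\qquad Q'=[\delta/2,1-\delta/2]^V.
$$

\subsection{Reservoirs as a source of noise}

Let $N_\eps$ be the kernel that flips each coordinate independently with
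probability $\eps$.

\begin{lemma}\label{l-latent}
\begin{itemize}
\item[(a)] Let $0<\eps<\delta$ and $w\in(\eps,1-\eps)^V$. Put
$\tilde w=(w-\eps\one)/(1-2\eps)$, and let $\tilde\Phi_t$ refer to the same
network with densities $\tilde\rho_x=(\rho_x-\eps)/(1-2\eps)$. Then
$\Phi_t(w)=\tilde\Phi_t(\tilde w)N_\eps$.
\item[(b)] There is a probability measure $\varpi$ on $Q$ such that
$\pi=\int\Phi_t(w)\,\varpi(dw)$ for all $t\ge0$. In particular, $\bar\rho\in Q$.
\end{itemize}
\end{lemma}

\begin{proof}
The identity in (a) is clear for $t=0$. The kernel $N_\eps$ commutes with
exchanges. Resampling $x$ at density $\tilde\rho_x$ and then applying $N_\eps$
has the same effect as applying $N_\eps$ and then resampling $x$ at density
$\rho_x$. So $N_\eps$ intertwines the two generators, and (a) follows.

Exchanges and resamplings map product measures with mean in $Q$ to measures of
the same kind. The convex hull of these measures is therefore invariant under
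the semigroup. It is compact, so it contains $\pi$. Now use $\pi=\pi\cP_t$.
\end{proof}

\begin{proposition}\label{p-score}
For all $t\ge0$, $w\in Q'$ and $h\in\RR^V$,
\begin{gather*}
\EE_we^{\phi_{w,h}}\le\exp\bigl(K\|P_t|h|\|_2^2\bigr),\qquad
|\phi_{w,h}|\le K\|P_t|h|\|_1,\\
\EE_w\phi_{w,h}^2+\sum_x\EE_w(D_x\phi_{w,h})^2\le K\|P_t|h|\|_2^2.
\end{gather*}
Moreover, $\Var_wF\le K\sum_x\EE_w(D_xF)^2$ for every function $F$.
\end{proposition}

\begin{proof}
Let $h\ge0$ and $\eps=\delta/4$. Differentiate the identity of Lemma
\ref{l-latent}(a) in the direction $h$. This shows that $\phi_{w,h}=\hat\phi$,
where $\phi$ is the score of $\tilde\Phi_t$ at $\tilde w$ in the direction
$h/(1-2\eps)$. By Corollary \ref{c-symbol}(a), $(\tilde\Phi_t(\tilde w),\phi)$ is
a proper pair with $q=P_th/(1-2\eps)$. Theorem \ref{t-CR} and Lemma
\ref{l-extra} now give all the claims for $h$ and for $-h$.

For general $h$ write $h=h^+-h^-$. The score is linear in $h$ and
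$0\le P_th^\pm\le P_t|h|$, so the claims follow by Cauchy--Schwarz.
\end{proof}

\subsection{Upper bounds in Theorems \ref{t-main} and \ref{t-sup}}

A deterministic initial state lies outside $Q'$. We reach it by extrapolation,
using stability in the variables $w$ once more.

\begin{lemma}[\cite{Kn}]\label{l-szasz}
Let $p(r_1,r_2)$ be real stable with $p(0,0)=1$, and write
$p(r,r)=\prod_j(1+\gamma_jr)$. Then the $\gamma_j$ are real, and for $r\in\CC$,
$$
|p(r,-r)|\le\exp\Bigl((\partial_1p-\partial_2p)(0,0)\Re r
+\tfrac12|r|^2\sum_j\gamma_j^2\Bigr).
$$
\end{lemma}

\begin{proof}
By \cite[Theorem 1.13]{BB} we have $p=\pm\det(M_0+r_1M_1+r_2M_2)$, where the
$M_i$ are real symmetric and $M_1,M_2$ are positive semidefinite. The matrix
$M_0$ is invertible since $p(0,0)\ne0$. Put $M=(M_1^{1/2}\ M_2^{1/2})$ and
$S=M^{\mathsf T}M_0^{-1}M$. Then $p=\det(I+(r_1I\oplus r_2I)S)$, and the nonzero
$\gamma_j$ are the nonzero eigenvalues of the symmetric matrix $S$. It remains
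to apply the inequality
$$
|\det(I+X)|^2=\det\bigl((I+X)^*(I+X)\bigr)\le\exp(2\Re\tr X+\tr X^*X)
$$
to $X=r(I\oplus-I)S$.
\end{proof}

\begin{proposition}\label{p-extra}
Let $w\in Q$ and $h\in[-1,1]^V$, and put
$\Lambda_r(\xi)=\Phi_t(w+rh,\xi)/\Phi_t(w,\xi)$. For all $r\in\CC$ with $|r|\le2$,
$$
\EE_w|\Lambda_r|^2\le\exp\bigl(K\|P_t|h|\|_2^2\bigr),\qquad
|\Lambda_r|\le\exp\bigl(K\|P_t|h|\|_1\bigr).
$$
\end{proposition}

\begin{proof}
Put $k=|h|$ and $w'=w+\frac\delta2k\in Q'$. Fix $\xi$. By Corollary
\ref{c-symbol}(b) and Hurwitz' theorem, Lemma \ref{l-szasz} applies to
$$
p(r_1,r_2)=\Phi_t(w+r_1h^++r_2h^-,\xi)/\Phi_t(w,\xi).
$$
Since $\Phi_t(w+rk,\xi)>0$ for $-\delta<r<\delta$, we have
$|\gamma_j|\le1/\delta$. Consequently
$$
\phi_{w,k}(\xi)-\phi_{w',k}(\xi)
=\sum_j\Bigl(\gamma_j-\frac{\gamma_j}{1+\delta\gamma_j/2}\Bigr)
\ge\frac\delta3\sum_j\gamma_j^2.
$$
As $\Lambda_r(\xi)=p(r,-r)$, the lemma gives
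\begin{equation}\label{e-point}
|\Lambda_r|\le\exp\Bigl(\phi_{w,h'}-\frac6\delta\phi_{w',k}\Bigr),\qquad
h'=(\Re r)h+\frac6\delta k.
\end{equation}
Here $|h'|\le Kk$, so the second claim follows from Proposition \ref{p-score}.

The function $r\mapsto\log p(r,r)$ is concave on $[0,\delta/2]$. Hence
$$
\Phi_t(w,\xi)\le\Phi_t(w',\xi)\exp\bigl(-\tfrac\delta2\phi_{w',k}(\xi)\bigr).
$$
Combining this with \eqref{e-point} and Cauchy--Schwarz, we find
$$
\bigl(\EE_w|\Lambda_r|^2\bigr)^2\le\EE_w\exp(4\phi_{w,h'})\cdot
\EE_{w'}\exp\Bigl(-\Bigl(\frac{24}\delta+\frac\delta2\Bigr)\phi_{w',k}\Bigr).
$$
By Proposition \ref{p-score}, each factor is at most $\exp(K\|P_tk\|_2^2)$.
\end{proof}

\begin{proof}[Proof of the upper bounds]
Let $\eta\in\{0,1\}^V$ and $w\in Q$, and apply Proposition \ref{p-extra} with
$h=\eta-w$. Since $|h|\le\one$, the choice $r=1$ gives
$$
\sum_\xi\frac{\cP_t(\eta,\xi)^2}{\Phi_t(w,\xi)}\le e^{KZ(t)}.
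$$
Integrate against $\varpi$. By Lemma \ref{l-latent}(b) and the convexity of
$u\mapsto1/u$, we obtain $1+\chi^2(t)\le e^{KZ(t)}$.

Next, fix $\xi$ and put $M=e^{KZ(t/2)}$. The function $f(u)=\Lambda_{2u}(\xi)/M$
is holomorphic and bounded by $1$ on the unit disk, with $f(0)=1/M$. By the
Schwarz--Pick lemma, $|f(1/2)-f(0)|\le1-f(0)^2$. Therefore
$|\Lambda_1(\xi)-1|\le M-1/M\le M^2-1$, that is,
$$
|\cP_t(\eta,\xi)-\Phi_t(w,\xi)|\le(M^2-1)\Phi_t(w,\xi).
$$
Integration against $\varpi$ yields $d_\infty(t)\le M^2-1$.
\end{proof}

\subsection{Lower bounds and proof of Corollary \ref{c-cutoff}}

\begin{proof}[Proof of the lower bounds]
Let $F(\xi)=\langle P_t\one,\xi\rangle$. By \eqref{e-mean}, its means under
$\cP_t(\one,\cdot)$ and $\cP_t(\zero,\cdot)$ differ by $Z(t)$. So for one of these
two laws, call it $\nu$, the means of $F$ under $\nu$ and $\pi$ differ by some
$a\ge Z(t)/2$. Both $\nu$ and $\pi$ are limits of measures $\Phi_u(w)$ with
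$w\in(0,1)^V$. By Lemma \ref{l-three}(a) their coordinates are negatively
correlated, so both variances of $F$ are at most $Z(t)/4$. Center $F$ at the
midpoint of the two means. Then Cauchy--Schwarz gives
$$
a^2\le\sum_\xi|\nu-\pi|\cdot\sum_\xi F^2(\nu+\pi)\le d(t)\bigl(Z(t)+a^2\bigr),
$$
whence $d(t)\ge Z(t)/(4+Z(t))$.

For separation, let $w\in Q$ and $h=\one-w\ge\delta\one$. By Corollary
\ref{c-symbol}(a) and the last claim of Lemma \ref{l-harnack},
$$
\frac d{dr}\log\Phi_t(w+rh,\zero)\le-\|P_th\|_1\le-\delta Z(t/2),\qquad0\le r<1.
$$
Thus $\cP_t(\one,\zero)\le e^{-\delta Z(t/2)}\Phi_t(w,\zero)$. Integrating against
$\varpi$ completes the proofs of Theorems \ref{t-main} and \ref{t-sup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-cutoff}]
The spectral theorem gives $Z(t+u)\le e^{-2\la u}Z(t)$ for $t,u\ge0$. By Theorem
\ref{t-main} and the inequality $4d(t)^2\le\chi^2(t)$, we have $d(t)\le\alpha$
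when $Z(t)\le\delta^A\alpha^2$, and $d(t)>\alpha$ when $Z(t)\ge4/(1-\alpha)$.
This proves the estimate. It follows that the two forms of the product
condition are equivalent and that they imply cutoff.

Conversely, $\eta\mapsto\langle\eta-\bar\rho,\psi\rangle$ is an eigenfunction of
$\cP_t$ with eigenvalue $e^{-\la t}$, by \eqref{e-mean}. Evaluating at a point
where its modulus is largest gives $2d(t)\ge e^{-\la t}$. Hence
$\la\,\tmix(\alpha)\ge\log\frac1{2\alpha}$. If cutoff holds, then
$\liminf\la\,\tmix(1/4)\ge\log\frac1{2\alpha}$ for every $\alpha\in(0,1)$.
\end{proof}

\section{The cutoff profile and applications}\label{s-profile}

\subsection{Reduction to product initial laws}

The next lemma shows that the correlations present at an intermediate time have
little effect on the final law.

\begin{lemma}\label{l-linear}
Let $w$ be an interior point of $Q'$ and let $\tau,u\ge0$. Then
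$$
\bigl\|\Phi_{\tau+u}(w)-\Phi_\tau\bigl(\bar\rho+P_u(w-\bar\rho)\bigr)\bigr\|_1
\le Kn\max_xP_{2\tau}(x,x).
$$
The same bound holds for $\|\pi-\Phi_\tau(\bar\rho)\|_1$.
\end{lemma}

\begin{proof}
By Corollary \ref{c-symbol}(b), $-\partial_x\log\Phi_\tau(\cdot,\xi)$ has
nonnegative imaginary part on $\HH^V$. Hence all second partial derivatives of
$\log\Phi_\tau(\cdot,\xi)$ are nonpositive on $(0,1)^V$. At a point $v\in Q'$ this
gives, for $h\in\RR^V$,
$$
\frac{|\partial_h^2\Phi_\tau|}{\Phi_\tau}
=\bigl|\phi_{v,h}^2+\partial_h^2\log\Phi_\tau\bigr|
\le\phi_{v,h}^2-\partial_{|h|}^2\log\Phi_\tau.
$$
Since $\Phi_\tau$ has constant mass, the mean of
$-\partial_{|h|}^2\log\Phi_\tau$ is $\EE_v\phi_{v,|h|}^2$. By Proposition
\ref{p-score},
\begin{equation}\label{e-second}
\|\partial_h^2\Phi_\tau(v)\|_1\le K\|P_\tau|h|\|_2^2
\le K\|h\|_1^2\max_xP_{2\tau}(x,x).
\end{equation}

Apply Lemma \ref{l-latent}(a) with $\eps=\delta/2$, and let $\zeta$ have law
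$\tilde\Phi_u(\tilde w)$. Then $\Xi=\frac\delta2\one+(1-\delta)\zeta$ lies in $Q'$,
and
$$
\Phi_{\tau+u}(w)=\EE\Phi_\tau(\Xi),\qquad\EE\Xi=\bar\rho+P_u(w-\bar\rho).
$$
Number the sites and put $\Xi_j=\EE[\Xi\mid\zeta_1,\ldots,\zeta_j]\in Q'$. Given
$\zeta_1,\ldots,\zeta_{j-1}$, the remaining coordinates have full support, and
they are strongly Rayleigh by Hurwitz' theorem. If $C$ is their covariance
matrix, then Lemma \ref{l-three}(a) gives
$$
\|\Xi_j-\Xi_{j-1}\|_1\le\sum_{y\ge j}|C_{jy}|/C_{jj}\le2.
$$
Expand $\Phi_\tau(\Xi_j)$ about $\Xi_{j-1}$ by Taylor's formula. The linear term
has mean zero, and \eqref{e-second} bounds the integral remainder. Summing over
$j$ proves the first claim. The second follows on letting $u\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t-profile}}

\begin{proof}[Proof of Theorem \ref{t-profile}]
It suffices to treat an arbitrary sequence of initial states $\eta$ and an
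arbitrary bounded sequence of shifts $s$. Put
$$
\tau=\frac{\log n}{4\la},\qquad u=t-\tau=\tau+\frac s\la,\qquad
h=\eta-\bar\rho,\qquad k=n^{1/4}\psi.
$$
By \eqref{e-hyp} and the spectral theorem,
$\max_xP_v(x,x)=O(e^{-\la v}/n)$ for $v\ge1/\la$, and
$\|\psi\|_\infty=O(n^{-1/2})$. Hence
\begin{equation}\label{e-small}
n\max_xP_{2\tau}(x,x)\to0,\quad\|P_uh\|_\infty\to0,\quad\|k\|_\infty\to0,
\quad P_\tau k=\psi.
\end{equation}

{\em Step 1: replacing the first part of the evolution by its mean.}
Consider the measure-valued polynomials
$$
E_n(r)=\Phi_t(\bar\rho+rh)-\Phi_\tau(\bar\rho+rP_uh).
$$
By Lemma \ref{l-linear}, $\|E_n(r)\|_1\to0$ for $0\le r\le\delta/4$. We have
$P_\tau|P_uh|\le P_t|h|\le P_t\one$ and $Z(t)\le e^{-2s}$. So Proposition
\ref{p-extra} bounds $\|E_n(r)\|_1$ uniformly on the disk $|r|\le2$. Apply
Vitali's theorem to the scalar product of $E_n(r)$ with the sign vector of
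$E_n(1)$. It gives $\|E_n(1)\|_1\to0$.

{\em Step 2: removing the higher modes.}
Write $P_uh=r_nk+g$, where
$$
r_n=e^{-s}\langle h,\psi\rangle/\sqrt n=O(1),\qquad
\|g\|_2\le\sqrt n\,e^{-\la_2u}.
$$
By \eqref{e-hyp}, $\|P_\tau|g|\|_2\le e^{-s}e^{-(\la_2-\la)u}\to0$. For large $n$
the segment from $\bar\rho+r_nk$ to $\bar\rho+P_uh$ lies in $Q'$, by
\eqref{e-small}. On it $\|\partial_g\Phi_\tau\|_1\le K\|P_\tau|g|\|_2$, by
Proposition \ref{p-score}. With Step 1 and Lemma \ref{l-linear} we conclude that
\begin{equation}\label{e-reduce}
\|\cP_t(\eta,\cdot)-\pi\|_{\TV}
=\|\Phi_\tau(\bar\rho+r_nk)-\Phi_\tau(\bar\rho)\|_{\TV}+o(1).
\end{equation}

{\em Step 3: expanding the likelihood ratio.}
In the rest of the proof $\xi$ has law $\Phi_\tau(\bar\rho)$. By Corollary
\ref{c-symbol}(b),
$$
\Lambda_r:=\frac{\Phi_\tau(\bar\rho+rk,\xi)}{\Phi_\tau(\bar\rho,\xi)}
=\prod_j(1+\gamma_jr)
$$
with real $\gamma_j=\gamma_j(\xi)$. This polynomial is positive on $(-R,R)$, where
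$R=\delta/\|k\|_\infty\to\infty$, so $|\gamma_j|\le1/R$. Put
$\phi=\phi_{\bar\rho,k}=\sum_j\gamma_j$ and $\Sigma=\sum_j\gamma_j^2$. Since
$\EE\Lambda_r=1$ for all $r$, we may define
\begin{equation}\label{e-sigma}
\sigma_n^2=\EE\phi^2=\EE\Sigma.
\end{equation}
This number does not depend on $\eta$ or $s$. By Proposition \ref{p-score},
$\sigma_n\le K$. Also
$\Cov(\phi,\langle\psi,\xi\rangle)=\langle\psi,P_\tau k\rangle=1$ and
$\Var\langle\psi,\xi\rangle\le1/4$, so $\sigma_n\ge2$.

We claim that $\Var\Sigma\to0$. Fix $\xi$ and $x$, and let
$$
f(r)=\frac{\Phi_\tau(\bar\rho+rk,\xi^{x,1})}{\Phi_\tau(\bar\rho+rk,\xi^{x,0})},
\qquad\ell=\log f.
$$
By Corollary \ref{c-symbol}(b), both $f$ and $-1/f$ are Pick functions, and
neither has a pole in $(-R,R)$. Lemma \ref{l-pick} gives
$|\ell''(0)\pm\ell'(0)^2|\le2\ell'(0)/R$ for both signs. Since
$\ell'(0)=D_x\phi$ and $\ell''(0)=-D_x\Sigma$, we obtain
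$|D_x\Sigma|\le2D_x\phi/R$. Proposition \ref{p-score} now yields
$$
\Var\Sigma\le K\sum_x\EE(D_x\Sigma)^2\le KR^{-2}\sum_x\EE(D_x\phi)^2\le KR^{-2},
$$
as claimed. Therefore, uniformly for bounded real $r$,
$$
\log\Lambda_r=r\phi-\tfrac12r^2\Sigma+O(\Sigma/R)
=r\phi-\tfrac12r^2\sigma_n^2+o(1)\quad\text{in probability}.
$$

{\em Step 4: the limit.}
Every subsequence has a further subsequence along which $\sigma_n\to\sigma$,
$r_n\to r_\infty$, and $\phi$ converges in law to some $\phi_\infty$. For real $r$
with $|r|<R$ we have $0\le\Lambda_r\le e^{r\phi}$. So for bounded $r$ the variables
$\Lambda_r$ are uniformly integrable, by Proposition \ref{p-score}. From
$\EE\Lambda_r=1$ we get $\EE e^{r\phi_\infty}=e^{r^2\sigma^2/2}$ for all real $r$.
Thus $\phi_\infty$ is centered normal with variance $\sigma^2$, and
$$
\tfrac12\EE|\Lambda_{r_n}-1|\to
\tfrac12\EE\bigl|e^{r_\infty\phi_\infty-r_\infty^2\sigma^2/2}-1\bigr|
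=\erf\bigl(\sigma|r_\infty|/\sqrt8\bigr).
$$
In view of \eqref{e-reduce}, this proves the first assertion.

Finally, put $a_n=\max_\eta|\langle\eta-\bar\rho,\psi\rangle|$. Then
$$
\sqrt n\ge a_n\ge\tfrac12\langle\one,\psi\rangle\ge\tfrac12\|\psi\|_\infty^{-1},
$$
so $a_n$ is of order $\sqrt n$. The second assertion holds with
$t_n=\la^{-1}\log(\sigma_na_n)$.
\end{proof}

\subsection{Boxes and nonamenable graphs}

In both examples $\delta$ is fixed and the densities in $[\delta,1-\delta]$ may
vary arbitrarily from site to site. On every network,
\begin{equation}\label{e-Z}
\langle\one,\psi\rangle^2e^{-2\la t}\le Z(t)\le ne^{-2\la t}.
\end{equation}

\begin{example}[A box between two plates]
Let $V=\{1,\ldots,L\}^d$ with $d$ fixed and unit conductances between nearest
neighbors. Let $\kappa_x=1$ if $x_1\in\{1,L\}$, and $\kappa_x=0$ otherwise. Then
$\la=2-2\cos\frac\pi{L+1}$, and $\la_2/\la$ tends to $4$ if $d=1$ and to $2$ if
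$d\ge2$. There is an orthonormal eigenbasis consisting of products of sines and
cosines, with entries of size $O(n^{-1/2})$, and $\tr P_{1/\la}=O(1)$. Thus
\eqref{e-hyp} holds. By \eqref{e-Z} and Corollary \ref{c-cutoff},
$$
\tmix(\alpha)=\frac{d\,L^2\log L}{2\pi^2}+O(L^2).
$$
The profile is Gaussian by Theorem \ref{t-profile}, and separation cutoff occurs
at twice this time by Theorem \ref{t-sup}.
\end{example}

\begin{example}[Nonamenable graphs]
Take an infinite graph of bounded degree whose Laplacian has spectrum bounded
away from $0$, such as a regular tree of degree at least $3$. Let $V$ be any
finite connected set of vertices, with unit conductances on the induced edges,
and let $\kappa_x$ be the number of neighbors of $x$ outside $V$. Then $\la$ is
bounded below independently of $V$. Moreover
$Z(t)\ge n\exp(-2t\max_x\kappa_x)$, so $t_*$ is of order $\log n$ by
\eqref{e-Z}. Hence every sequence of such sets with $n\to\infty$ has cutoff,
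with a window of bounded width.
\end{example}

\end{document}
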